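\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{assF}{Assumption (F)}
\newtheorem*{assT}{Assumption (T)}
\newtheorem*{assS}{Assumption (S)}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\title{Stability of infinite soliton and kink-soliton trains\\ for nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

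\begin{abstract}
We prove that finite energy trains of infinitely many ground state solitons are orbitally stable in $H^1$, under an explicit separation condition on the velocities. This holds in every dimension, for all $L^2$-subcritical powers and all energy subcritical focusing-defocusing double powers. The velocities may accumulate, and the train may carry radiation of arbitrary size. On the line we also prove the stability of infinite kink-soliton trains. For such trains this answers a question of Le Coz and Tsai. The proof involves no linearization. We show that the distribution of mass in velocity space can only spread, in the convex order, and we compare the transport cost of this spreading with the binding energy it can release. The same argument gives a bound for large perturbations, with a constant independent of the number of solitons.

\smallskip
\noindent{\it Keywords:}\quad soliton train, kink, orbital stability, convex order, nonlinear Schr\"odinger equations.

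\smallskip
\noindent{\it 2020 Mathematics Subject Classification:} 35Q55 (35B35, 35C08, 49Q22).
\end{abstract}

\section{Introduction}

This paper concerns the large time dynamics of the equation
\begin{equation}\label{nls}\tag{\textsc{nls}}
i\partial_tu+\Delta u+f(u)=0,\qquad u:\R\times\R^d\to\mathbb C,\quad d\ge1 .
\end{equation}
Le Coz, Li and Tsai \cite{LLT} and Le Coz and Tsai \cite{LT} constructed \emph{infinite soliton trains}, that is, solutions asymptotic to a sum of infinitely many solitons. For $d=1$, a kink is attached to such a train in \cite{LT}. Our purpose is to show that these configurations survive perturbations. The two nonlinearities to keep in mind are
\begin{align}
f(u)&=|u|^\alpha u, &&0<\alpha<4/d,\label{pure}\\
f(u)&=|u|^\alpha u-|u|^\beta u, &&0<\alpha<\beta<\alpha_{\max},\label{double}
\end{align}
where $\alpha_{\max}$ equals $4/(d-2)$ if $d\ge3$ and $\infty$ otherwise.

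We begin with what is known. Outside the integrable case, solutions with finitely many solitons were built in \cite{Me,MM,CMM,CLC}. Infinite trains appear in \cite{Ka} for the integrable equation and in \cite{LLT,LT,LinT} in general. A single ground state is stable by Cazenave and Lions \cite{CL} and Weinstein \cite{We}, and a single kink by Holmer, Kevrekidis and Pelinovsky \cite{HKP}. Martel, Merle and Tsai \cite{MMT} proved the $H^1$ stability of finite sums of solitons for $d\le3$. They assume a lower bound on the relative speeds and a flatness condition on $f$ at $0$, which excludes \eqref{pure}. For finite sums one also has asymptotic stability in stronger norms under spectral hypotheses \cite{Pe,RSS,CM}, and stability for the integrable equation \cite{KT}. The survey \cite[Section 3.4]{LT2} lists the stability of infinite trains and of kink-soliton solutions as completely open, and we know of no later publication on it.

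The problem does not reduce to the finite case. If the first $N$ solitons are stable, the size of the perturbations they tolerate tends to $0$ with the $N$-th soliton, and nothing guarantees that the remaining solitons are that small. One has to exclude a cascade in which small solitons merge, release energy, and disturb larger and larger ones.

Let us fix the setting.

\begin{assF}
We have $f(u)=g(|u|^2)u$ with $g\in C([0,\infty),\R)\cap C^1((0,\infty))$ and $g(0)=0$. Let $G(s)=\int_0^sg$ and $\Pi(s)=sg(s)-G(s)$. For some $0<\alpha_1\le\alpha_2<\alpha_{\max}$ and $0<\sigma_1\le\sigma_2<2/d$,
\[
|sg'(s)|\le C(s^{\alpha_1/2}+s^{\alpha_2/2}),\qquad \Pi(s)\le C(s^{1+\sigma_1}+s^{1+\sigma_2}),\qquad s>0 .
\]
\end{assF}

The bound on $\Pi$ is one-sided, so both \eqref{pure} and \eqref{double} are allowed. Since $(G/s)'=\Pi/s^2$, the function $G$ obeys the same upper bound. The mass and the energy
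\[
M(u)=\int|u|^2,\qquad E(u)=\int|\nabla u|^2-G(|u|^2)
\]
are conserved, and they bound the $H^1$ norm. Hence $H^1$ solutions are global \cite{Ca}.

The \emph{binding energy} at mass $m$ is $B(m)=-\inf\{E(u):M(u)=m\}$. If $B(m)>0$, the set $\cS(m)$ of minimizers is nonempty, and we call its elements \emph{ground states}. It is invariant under translations and phase rotations. The function $B$ is nondecreasing and locally Lipschitz (Lemma \ref{lem:B}), and we put
\[
\om^+(m)=\inf_{m'>m}\operatorname{Lip}\big(B|_{[0,m']}\big),\qquad
\om^-(m)=\liminf_{m'\uparrow m}\frac{B(m)-B(m')}{m-m'},\qquad \om^-(0)=0 .
\]
For \eqref{pure}, $\cS(m)$ is a single orbit \cite{CL,Kw}, and $\om^\pm(m)=B'(m)=c\,m^{2\alpha/(4-d\alpha)}$ is its frequency.

A ground state $\phi_j$ solves $\Delta\phi_j+f(\phi_j)=\om_j\phi_j$ for some $\om_j$. It generates solitons with velocity $v_j=2\xi_j$,
\[
R_j(t,x)=e^{i(\xi_j\cdot x-|\xi_j|^2t+\om_jt+\gamma_j)}\phi_j(x-x_j-2\xi_jt).
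\]
We study profiles of the form predicted by the soliton resolution conjecture,
\begin{equation}\label{W}
W(t)=\sum_jR_j(t)+e^{it\Delta}u_+ .
\end{equation}

\begin{assT}
The index $j$ ranges over an at most countable set. The $\xi_j$ are distinct, $B(m_j)>0$, $\phi_j\in\cS(m_j)$, $u_+\in H^1$, and
\begin{equation}\label{sum}
\sum_j(1+|\xi_j|)\,m_j^{1/2}<\infty .
\end{equation}
\end{assT}

Condition \eqref{sum} makes the series \eqref{W} converge absolutely in $H^1$. For \eqref{pure} it is the condition $V_*<\infty$ of \cite{LT}.

Throughout the paper, $y$ stands for $x/2t$ in integrals over $x$. The \emph{velocity distribution} of $w\in L^2$ at time $t$ is the measure $\nu_t[w]$ given by $\int h\,d\nu_t[w]=\int h(x/2t)|w|^2dx$. For a solution we write $\nu_t=\nu_t[u(t)]$. Convergence of measures is always tested against bounded continuous functions. It is metrized by
\[
\dd(\mu,\nu)=\sup\Big\{\int h\,d(\mu-\nu):\ |h|\le1,\ \operatorname{Lip}h\le1\Big\}.
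\]
As $t\to\infty$, the velocity distribution of $W(t)$ tends to
\begin{equation}\label{nu}
\nu=\sum_jm_j\delta_{\xi_j}+|\hat u_+(y)|^2dy ,
\end{equation}
where the Fourier transform is unitary. Our separation condition involves only this measure.

\begin{assS}
There are $\theta\in(0,1)$ and $r_0>0$ such that
\begin{equation}\label{S1}
\om^+(\nu\{z\})-\om^-(\nu\{y\})\le\theta|y-z|^2\quad\text{for all distinct }y,z\in\supp\nu ,
\end{equation}
and every closed ball $D$ of radius $r\le r_0$ containing two or more points of $\supp\nu$ satisfies
\begin{equation}\label{S2}
\om^+(\nu(D))\le\theta r^2 .
\end{equation}
\end{assS}

Condition \eqref{S1} says that moving a little mass onto a soliton costs more kinetic energy than it releases in binding energy. Condition \eqref{S2} says the same of merging a small cluster.

\subsection{Infinite soliton trains}

Our main result is the following.

\begin{theorem}[Stability of infinite trains]\label{th1}
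Let $d\ge1$ and assume (F), (T) and (S). For every $\e>0$ there exist $\delta>0$ and $T_0>0$ with the following property. Let $u$ solve \eqref{nls} and satisfy $\norm{u(T)-W(T)}_{H^1}\le\delta$ for some $T\ge T_0$. Then for every $t\ge T$ we have $\dd(\nu_t,\nu)\le\e$ and
\begin{equation}\label{dec}
u(t,x)=\sum_je^{i\xi_j\cdot x}\psi_j(t,x)+\eta(t,x),\qquad \psi_j(t)\in\cS(m_j),
\end{equation}
where
\begin{equation}\label{rem}
\norm{\eta(t)}_{L^{2+\alpha_2}}+\big|\norm{\eta(t)}_{H^1}-\norm{u_+}_{H^1}\big|\le\e .
\end{equation}
\end{theorem}

For \eqref{pure} and $u_+=0$, this says that $u(t)$ stays within $\e$ of $\sum_jR_j(t)$ in $H^1$, up to a translation and a phase rotation of each soliton.

\begin{remark}[The trains of Le Coz and Tsai]
For \eqref{pure} and $u_+=0$, Assumption (S) holds if
\begin{equation}\label{gap}
\inf_{j\ne k}\big(|v_j-v_k|^2-4|\om_j-\om_k|\big)>0 .
\end{equation}
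Indeed \eqref{S1} follows because the $\om_j$ are bounded, and \eqref{S2} is void for small $r_0$. This is the speed condition found for $d=1$ in \cite{MMT}. It follows from the high speed hypothesis $\sqrt{\om_j}\,|v_j-v_k|\ge v_\sharp$ of \cite{LT} once $v_\sharp>2\sup_j\om_j$. In \cite{LT} one finds exact solutions $U$ with $\norm{U(t)-W(t)}_{H^1}\to0$. By continuity of the flow, Theorem \ref{th1} applies to all solutions starting in an $H^1$ neighborhood of $U(0)$. Thus these trains are orbitally stable when they are built on ground states.

For \eqref{double} we have $\om^+\le\sup g<1$. Hence, when $u_+=0$, relative speeds $|v_j-v_k|\ge2$ suffice, whatever the masses.
\end{remark}

\begin{remark}[Accumulating velocities]
No lower bound on the relative speeds is required. For \eqref{pure}, take $\xi_j=2^{-j}\xi$ and $\om_j=c\,4^{-j}|\xi|^2$ with $\xi\ne0$. If $j$ is the first index in a ball containing two points of $\supp\nu$, that ball has radius at least $2^{-j-2}|\xi|$ and mass $O(m_j)$. So (S) holds for small $c$.
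\end{remark}

\begin{remark}[Large radiation]
Consider \eqref{pure} with $\alpha>2/d$. Then $\om^+(Cr^d)=o(r^2)$ as $r\to0$. Hence a train satisfying \eqref{gap} may be accompanied by any $u_+\in H^1$ such that $\hat u_+$ is bounded and $\inf_j(\operatorname{dist}(\xi_j,\supp\hat u_+)^2-\om_j)>0$. No smallness of $u_+$ is needed.
\end{remark}

When \eqref{S2} holds at all scales, the solitons may be replaced by arbitrary functions.

\begin{theorem}[Large perturbations]\label{th2}
Assume (F). Let the $\xi_j$ be distinct, and let $U_j\in H^1$ satisfy $\im\int\bar U_j\nabla U_j=0$ and $\sum_j(1+|\xi_j|)\norm{U_j}_{H^1}<\infty$. Put $m_j=M(U_j)$ and
\[
X=\sum_j\big(E(U_j)+B(m_j)\big)\ge0 .
\]
Suppose that $\nu=\sum_jm_j\delta_{\xi_j}$ satisfies \eqref{S2} with $\theta<1$ and $r_0=\infty$. Let $\e>0$, let $T$ be large enough, and let $u$ be the solution with $u(T,x)=\sum_je^{i\xi_j\cdot x}U_j(x-2\xi_jT)$. Then for every $t\ge T$ we have
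\[
E(|u(t)|)\le\sum_jE(U_j)+\e ,
\]
and there is a measure $\mu$ with $\dd(\nu_t,\mu)\le\e$ and $\cC(\nu,\mu)\le X/(1-\theta)$.
\end{theorem}

Here $\cC(\nu,\mu)=\min_\pi\int|y-y'|^2d\pi$ is the quadratic transport cost between measures of equal mass. The minimum is over all couplings $\pi$ of $\nu$ and $\mu$.

\begin{remark}[Independence of the number of solitons]
The mass exchanged between the pieces is thus bounded linearly by their total excess energy $X$, which need not be small. For \eqref{double} the hypothesis holds with $\theta=\sup g$ whenever $|v_j-v_k|\ge4$, for any number of pieces of any sizes. Only $T$ depends on the configuration.
\end{remark}

\subsection{Infinite kink-soliton trains}

Now let $d=1$ and let $f$ be given by \eqref{double}. The function $G(s^2)/s^2$ on $(0,\infty)$ reaches its maximum $\om_0$ at a single point $b$, and
\begin{equation}\label{V}
V(s):=\om_0s^2-G(s^2)\ge c\min(s^2,(s-b)^2),\qquad s\ge0 .
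\end{equation}
The kink is $K(t,x)=e^{i\om_0t}\phi_K(x)$, where $\phi_K'=-\sqrt{V(\phi_K)}$, $\phi_K(-\infty)=b$ and $\phi_K(+\infty)=0$. By Galilean invariance we may take it at rest. We require
\begin{equation}\label{SK}
y_*:=\inf\supp\nu>0,\qquad \om_0-\om^-(\nu\{y\})\le\theta y^2\quad\text{for }y\in\supp\nu .
\end{equation}
This holds for some $\theta<1$ if $y_*>\sqrt{\om_0}$. Fix smooth $\Theta_\pm\ge0$ with $\Theta_-^2+\Theta_+^2=1$, $\Theta_+=0$ on $(-\infty,y_*/2]$ and $\Theta_-=0$ on $[3y_*/4,\infty)$. Write $u^\pm=\Theta_\pm(x/2t)u$.

\begin{theorem}[Stability of infinite kink-soliton trains]\label{th3}
Assume (T), (S) and \eqref{SK}, with $\nu\ne0$. For every $\e>0$ there exist $\delta>0$ and $T_0>0$ with the following property. Let $u\in K+C(\R,H^1)$ solve \eqref{nls} and satisfy $\norm{u(T)-K(T)-W(T)}_{H^1}\le\delta$ for some $T\ge T_0$. Then for every $t\ge T$ the function $u^+(t)$ has a decomposition \eqref{dec}--\eqref{rem}, and
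\begin{equation}\label{kinkclose}
\inf_{z\in\R}\big\lVert|u^-(t)|-\phi_K(\cdot-z)\big\rVert_{H^1}
+\Big\lVert\frac{\im(\overline{u^-}\partial_xu^-)}{|u^-|}(t)\Big\rVert_{L^2}\le\e .
\end{equation}
\end{theorem}

\begin{remark}[Scope of the results]
The stability is orbital, and solitons of size below $\e$ are not followed individually. We do not treat excited states, nor the trains of \cite{LT} whose soliton part has infinite energy. We do not claim that (S) is necessary.
\end{remark}

The proofs combine three facts. First, $\nu_t$ asymptotically increases in the convex order, so by a theorem of Strassen \cite{St} the cost $\cC(\nu,\nu_t)$ is at most the increase of the second moment. Second, this increase is at most the binding energy released. Third, under (S) the binding energy released is at most a fraction of $\cC(\nu,\nu_t)$. Hence $\nu_t$ cannot move.

Monotonicity of localized momenta was introduced for \eqref{nls} in \cite{MMT}. To obtain it without flatness we let the weight depend on the solution, through a maximization. This is inspired by the convex functions of Graf \cite{Gr} and Derezi\'nski \cite{De} in $N$-body scattering. Velocity distributions were recently used by Jia \cite{Ji} for an $L^2$-supercritical equation. The final compactness step follows \cite{CL}.

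Section \ref{sec2} contains the variational estimates and Section \ref{sec3} the dynamical ones. Theorems \ref{th1} and \ref{th2} are proved in Section \ref{sec4}, and Theorem \ref{th3} in Section \ref{sec5}. Assumption (F) is in force throughout.

\section{Ground states and binding energy}\label{sec2}

We use the Brezis--Lieb lemma \cite{BL} and Lions' vanishing lemma \cite{Li}. The latter states that, on bounded subsets of $H^1$ and for $2<q<2+\alpha_{\max}$, the norm $\norm{w}_{L^q}$ tends to $0$ with $\sup_z\int_{|x-z|\le1}|w|^2$. The next lemma is essentially contained in \cite{CL,Li}.

\begin{lemma}\label{lem:B}
(i) The ratio $B(m)/m$ is finite, nonnegative and nondecreasing. In particular $B$ is superadditive.

(ii) For $m$ in a bounded set, $\om^+(m)\le Cm^{\alpha_1/2}$, and $\norm{\phi}_{H^1}^2\le Cm$ for $\phi\in\cS(m)$. Moreover $\om^+\le\sup g$.

(iii) Suppose $B(m)>0$, $M(w_n)\to m$ and $E(w_n)\to-B(m)$. Then a subsequence of translates of $w_n$ converges in $H^1$ to an element of $\cS(m)$.
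\end{lemma}

\begin{proof}
Spreading a function at fixed mass gives $B\ge0$. Let $E(w)\le M(w)=m$ and $k=\norm{\nabla w}_2^2/m$. The Gagliardo--Nirenberg inequality gives $k\le1+C\sum_im^{\sigma_i}k^{d\sigma_i/2}$. So $k$ is bounded for bounded $m$, and $B$ is finite. For $\lambda>1$ and $w\ne0$,
\begin{equation}\label{dil}
M(w(\cdot/\lambda))=\lambda^dM(w),\qquad E(w(\cdot/\lambda))<\lambda^dE(w).
\end{equation}
This proves (i). For $w$ as above and $m'<m$,
\[
E\big(\sqrt{m'/m}\,w\big)-E(w)\le\int G(|w|^2)-G\big(\tfrac{m'}m|w|^2\big)\le(m-m')\min(Cm^{\alpha_1/2},\sup g),
\]
which gives (ii).

In (iii), vanishing is excluded since $B(m)>0$. So translates of a subsequence converge weakly to some $\phi$ of mass $m'>0$. The Brezis--Lieb lemma gives $-B(m)\ge E(\phi)-B(m-m')$. If $m'<m$, then $E(\phi)>-\frac{m'}mB(m)$ by \eqref{dil} and $B(m-m')\le\frac{m-m'}mB(m)$ by (i), a contradiction. Hence the convergence holds in $L^2$ and $\phi\in\cS(m)$. Convergence of the energies gives convergence in $H^1$.
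\end{proof}

Thus $\om^+$ is nondecreasing and right continuous, $\om^+(0)=0$, and $0\le\om^-\le\om^+$. Ground states have zero momentum, since otherwise a boost would lower their energy. For a finite measure $\mu$ of total mass $|\mu|$, define
\[
\cB(\mu)=\sum_{y\in\R^d}B(\mu\{y\})\le B(|\mu|).
\]

\begin{lemma}\label{lem:conc}
Let $w_n$ be bounded in $H^1$, $t_n\to\infty$ and $\nu_{t_n}[w_n]\to\mu$. Then
\[
\liminf E(w_n)\ge-\cB(\mu).
\]
Moreover, for each atom $y_j$ of $\mu$, of mass $\mu_j$, there are functions $w_{j,n}$ with $\nu_{t_n}[w_{j,n}]\to\mu_j\delta_{y_j}$ and
\begin{equation}\label{rest}
\nu_{t_n}\Big[w_n-\sum_{j\in F}w_{j,n}\Big]\to\mu-\sum_{j\in F}\mu_j\delta_{y_j}\quad\text{for every finite set }F .
\end{equation}
If $E(w_n)\to-\cB(\mu)$, then $E(w_{j,n})\to-B(\mu_j)$ for every $j$.
\end{lemma}

\begin{proof}
Let $r_n\to0$ so slowly that $r_nt_n\to\infty$ and that, for each $j$, the $\nu_{t_n}[w_n]$-masses of the balls of radii $r_n$ and $2r_n$ about $y_j$ both tend to $\mu_j$. Take $0\le\Theta\le1$, equal to $1$ on $\{|y|\le1\}$ and to $0$ on $\{|y|\ge2\}$, with $\Theta$ and $\sqrt{1-\Theta^2}$ smooth. Put
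\[
\Theta_j=\Theta\Big(\frac{y-y_j}{r_n}\Big),\qquad w_{j,n}=\Theta_jw_n,\qquad
\tilde w_n=\Big(1-\sum_{j\le N}\Theta_j^2\Big)^{1/2}w_n .
\]
The mass in the transition regions tends to $0$, and so do the gradients of the cut-offs. This gives \eqref{rest} and, for fixed $N$,
\[
E(w_n)=\sum_{j\le N}E(w_{j,n})+E(\tilde w_n)+o(1).
\]
We have $\liminf E(w_{j,n})\ge-B(\mu_j)$. Also $\nu_{t_n}[\tilde w_n]$ converges to a measure whose atoms have mass at most $\sup_{j>N}\mu_j$. Asymptotically, this number bounds the mass of $\tilde w_n$ in any unit ball. By the vanishing lemma, $\liminf_nE(\tilde w_n)\ge-\e_N$ with $\e_N\to0$. Letting $N\to\infty$ proves both statements about energies.
\end{proof}

The next proposition is the only place where (S) is used.

\begin{proposition}[Binding energy and transport cost]\label{prop:static}
Let $|\mu|=|\nu|$.

(i) If $\nu$ satisfies \eqref{S2} with $r_0=\infty$, then $\cB(\mu)-\cB(\nu)\le\theta\,\cC(\nu,\mu)$.

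(ii) If $\nu$ satisfies (S), there are $\theta'<1$ and $\delta_0>0$ such that $\cB(\mu)-\cB(\nu)\le\theta'\cC(\nu,\mu)$ whenever $\dd(\mu,\nu)\le\delta_0$.
\end{proposition}

\begin{proof}
Let $\pi$ be a coupling of $\nu$ and $\mu$. Split it as $\pi_s+\pi_l$, where $\pi_s$ is the restriction to $\{|y-y'|\le r_0\}$. Let $\nu_s,\mu_s$ be the marginals of $\pi_s$.

\emph{Step 1: short moves.} Fix an atom $y'$ of $\mu_s$ and put $\lambda=\pi_s(\cdot\times\{y'\})\le\nu$. Let $\bar y$ be a point of $\supp\nu$ nearest to $y'$. For $0<m<|\lambda|$, let $D_m$ be the smallest closed ball centered at $y'$ with $\lambda(D_m)\ge m$. Its radius $r(m)\le r_0$ satisfies $\int_0^{|\lambda|}r(m)^2dm=\int|y-y'|^2d\lambda$.

If $m>\lambda\{\bar y\}$, then $D_m$ contains a point of $\supp\nu$ other than $\bar y$, and therefore contains $\bar y$ too. By \eqref{S2}, $B'(m)\le\om^+(\nu(D_m))\le\theta r(m)^2$ for almost every such $m$. Integrating,
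\[
B(\mu_s\{y'\})\le B(\pi_s\{(\bar y,y')\})+\theta\int|y-y'|^2d\lambda .
\]
We sum over $y'$ and use superadditivity to get
\begin{equation}\label{short}
\cB(\mu_s)\le\cB(\nu_s)+\theta\int|y-y'|^2d\pi_s .
\end{equation}
This proves (i).

\emph{Step 2: long moves.} Let $r_0<\infty$, and fix $\ell\ge r_0$ with $\theta\ell^2\ge\om^+(|\nu|)$. Choose $\pi$ to minimize $\cC_\ell=\int\min(|y-y'|^2,\ell^2)d\pi$. Then $\cC_\ell\le\cC(\nu,\mu)$, and $\cC_\ell\le C\dd(\mu,\nu)$ by Kantorovich--Rubinstein duality.

Let $q(y)$ be the slope of $B$ between $\nu_s\{y\}$ and $\nu\{y\}$, and $q'(y')$ its slope between $\mu_s\{y'\}$ and $\mu\{y'\}$. A slope is set to $0$ when the two masses agree. Then
\begin{equation}\label{long}
\cB(\mu)-\cB(\nu)=\cB(\mu_s)-\cB(\nu_s)+\int\big(q'(y')-q(y)\big)d\pi_l .
\end{equation}

We now choose the constants. Take $\e\in(0,r_0)$ with $\theta':=\theta(1+\e/r_0)^2+2\e/r_0^2<1$, and $m_*>0$ with $\om^+(m_*)\le\e$. Let $Z$ be the finite set of atoms of $\nu$ of mass at least $m_*/2$. Take $\kappa\in(0,m_*/4)$ such that, for $z\in Z$ and $m=\nu\{z\}$,
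\[
\om^+(m+2\kappa)\le\om^+(m)+\e,\qquad \frac{B(m)-B(m-k)}k\ge\om^-(m)-\e\quad(0<k\le\kappa).
\]
By compactness there is $\varrho\in(0,\e)$ such that each closed ball of radius $\varrho$ either has $\nu$-mass at most $3m_*/4$, or contains some $z\in Z$ and has $\nu$-mass at most $\nu\{z\}+\kappa$. Finally take $\delta_0$ so small that $\pi(|y-y'|>\varrho)\le\kappa$.

For $\pi_l$-almost every $(y,y')$ we have $y\in\supp\nu$ and $q(y)\ge\om^-(\nu\{y\})-\e$. For $y\in Z$ this follows from the choice of $\kappa$, and for $y\notin Z$ from $q\ge0$ and the choice of $m_*$. Next, $q'(y')\le\om^+(\mu\{y'\})$, and $\mu\{y'\}$ exceeds the $\nu$-mass of the ball of radius $\varrho$ about $y'$ by at most $\kappa$. So either $q'(y')\le\e$, or $q'(y')\le\om^+(\nu\{z\})+\e$ for some $z\in Z$ with $|z-y'|\le\e$. In the second case $z\ne y$, since $|y-y'|>r_0$, and \eqref{S1} applies. In both cases
\[
q'(y')-q(y)\le\theta(|y-y'|+\e)^2+2\e\le\theta'|y-y'|^2 .
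\]
Also $q'-q\le\om^+(|\nu|)\le\theta\ell^2$. With \eqref{short} and \eqref{long}, this gives $\cB(\mu)-\cB(\nu)\le\theta'\cC_\ell$.
\end{proof}

\section{The monotonicity argument}\label{sec3}

For a solution $u$ write $\rho=|u|^2$ and $p=\im(\bar u\nabla u)$. Then $\partial_t\rho+2\operatorname{div}p=0$. For a smooth real weight $a(t,x)$ such that the derivatives below are bounded, we have the virial identity
\begin{multline}\label{virial}
\frac d{dt}\int\partial_ta\,\rho+2\nabla a\cdot p
=\int\partial_t^2a\,\rho+4\nabla\partial_ta\cdot p+4\nabla^2a(\nabla u,\nabla\bar u)\\
-\int\Delta^2a\,\rho-2\int\Delta a\,\Pi(\rho).
\end{multline}
The first integrand on the right is the space-time Hessian of $a$, as a Hermitian form, evaluated at $(u,-2i\nabla u)$. It is nonnegative if $a$ is convex in $(t,x)$. The last term has the wrong sign.

We call $\varphi\in C^1(\R^d)$ \emph{admissible} if it is convex and both $\nabla\varphi$ and $\varphi-y\cdot\nabla\varphi$ are bounded. Set
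\[
P_\varphi(t,u)=\int(\varphi-y\cdot\nabla\varphi)(y)\,\rho+\nabla\varphi(y)\cdot p\ dx .
\]
Along a solution we write $P_\varphi(t)$. Formally, this is the derivative of $t\int\varphi\,d\nu_t$.

\begin{proposition}[Almost monotonicity]\label{prop:mono}
Let $\varphi$ be admissible and $A,L,\e>0$. There is $T_0$ such that, if $t_1\ge T\ge T_0$ and $u$ is a solution with $\norm{u(t)}_{H^1}\le A$ on $[T,t_1]$, then
\[
P_\varphi(t_1)\ge P_\varphi(T)-C_0\Big(\e+\max_{s\in\{T,t_1\}}\nu_s(|y|>L)^{1/2}\Big).
\]
The constant $C_0$ depends only on $\varphi$ and $A$.
\end{proposition}

\begin{proof}
We concentrate $\Delta a$ on thin walls, and then shift the walls so that they carry little mass. Constants $C$ may depend on everything except $u$ and the times.

\emph{Step 1: the weights.} Let $n_k\cdot y+c_k$ be the distinct tangent planes of $\varphi$ at the points of a finite net of $\{|y|\le L+1\}$. Their slopes $n_k$ are distinct. Call $k$ active at $y$ if it maximizes $n_k\cdot y+c_k$. An affine minorant of $\varphi$ that almost touches it at a point is close to the tangent plane there, locally uniformly. So for a fine enough net there is $\varrho>0$ such that
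\begin{equation}\label{active}
|n_k-\nabla\varphi(y)|+|c_k-\varphi(y)+y\cdot\nabla\varphi(y)|\le\e
\end{equation}
whenever $|y|\le L$ and $k$ is active at a point within $\varrho$ of $y$.

Let $a_*(t,x)=\max_k(\frac12n_k\cdot x+c_kt)$. Let $\Gamma(t,x)$ be the difference between the largest and the second largest of these numbers. Both functions are Lipschitz. (If there is only one plane, the result follows from \eqref{active} and the conservation of mass and momentum.) Take an even $\chi\in C_c^\infty(\{|z|<1\})$ with $\chi\ge0$ and $\int\chi=1$. For $\zeta\in\R^d$ put
\[
a_\zeta(t,x)=\int a_*(t,x-\zeta t+\sqrt t\,z)\chi(z)\,dz .
\]
For $t\ge1$ and $|\zeta|\le1$ this function is smooth, its first and second derivatives are bounded, and $|\nabla^ka_\zeta|\le Ct^{(1-k)/2}$ for $1\le k\le4$. With $\sqrt t$ replaced by an independent variable, it would be jointly convex and Lipschitz. Hence its space-time Hessian is nonnegative up to an error $O(t^{-3/2})$ in the entry $\partial_t^2$. Finally $\Delta a_\zeta\ge0$, and $\Delta a_\zeta=0$ unless $\Gamma(t,x-\zeta t)\le C\sqrt t$.

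For a large constant $\Lambda$, define
\[
\Phi_\zeta(t)=\int(a_\zeta-a_0)\rho\,dx+\int_T^t\!\!\int(\partial_ta_0\,\rho+2\nabla a_0\cdot p)\,dx\,dt'-\Lambda t|\zeta|^2 .
\]
This is a finite substitute for $\int a_\zeta\rho-\Lambda t|\zeta|^2$, and
\begin{equation}\label{Phi1}
\Phi_\zeta'(t)=\int\partial_ta_\zeta\,\rho+2\nabla a_\zeta\cdot p\ dx-\Lambda|\zeta|^2 .
\end{equation}
By \eqref{virial} and (F), for $|\zeta|\le1$,
\begin{equation}\label{Phi2}
\Phi_\zeta''(t)\ge-Ct^{-3/2}-Ct^{-1/2}\int_{\supp\Delta a_\zeta(t)}\big(\rho^{1+\sigma_1}+\rho^{1+\sigma_2}\big)dx .
\end{equation}
Since $|a_\zeta-a_0|\le Ct|\zeta|$, for each $s$ the map $\zeta\mapsto\Phi_\zeta(s)$ has a maximizer $\zeta(s)$, and $|\zeta(s)|=O(1/\Lambda)$. Put $\Psi(s)=\Phi'_\zeta(s)|_{\zeta=\zeta(s)}$.

Up to $O(|\zeta|+s^{-1/2})$, the pair $(\partial_ta_\zeta,2\nabla a_\zeta)(s,x)$ is an average of pairs $(c_k,n_k)$ with $k$ active within $|\zeta|+s^{-1/2}$ of $y$. By \eqref{active} and \eqref{Phi1}, we can fix $\Lambda$ so large that $|\zeta(s)|\le1$ and, for large $s$,
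\begin{equation}\label{PsiP}
|\Psi(s)-P_\varphi(s)|\le C_0\big(\e+\nu_s(|y|>L)^{1/2}\big).
\end{equation}
It remains to show that $\Psi$ is almost increasing.

\emph{Step 2: the optimal walls carry little mass.} Fix $s$, let $\zeta=\zeta(s)$, and let $I\subset[T,t_1]$ be an interval of length at most $1$ containing $s$. For $t\in I$, $\Delta a_\zeta(t)$ is supported in a set $\{\Gamma(s,x-\zeta s)\le C_1\sqrt s\}$. Choose a smooth $0\le\psi(x)\le1$, equal to $1$ on this set and supported in $N=\{\Gamma(s,x-\zeta s)\le C_2\sqrt s\}$, with $|\nabla\psi|+|\Delta\psi|\le Cs^{-1/2}$.

For $h>0$, average the inequality $\Phi_{\zeta-hz/s}(s)\le\Phi_\zeta(s)$ against $\chi(z)dz$. Since $\chi$ is even,
\begin{equation}\label{second}
\int\Big[\int a_\zeta(s,x+hz)\chi(z)dz-a_\zeta(s,x)\Big]\rho(s,x)\,dx\le\frac{\Lambda h^2}s .
\end{equation}
The bracket is nonnegative by convexity. If $k,l$ are the two leading indices at $(s,x)$, then
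\[
a_*(s,x+hz)\ge a_*(s,x)-\Gamma(s,x)+\tfrac h2\max(n_k\cdot z,n_l\cdot z).
\]
The last term has average at least $ch$ with $c>0$, because $n_k\ne n_l$. Also $|a_\zeta(s,x)-a_*(s,x-\zeta s)|\le C\sqrt s$. So on $N$ the bracket in \eqref{second} is at least $ch-C\sqrt s$. Taking for $h$ a large multiple of $\sqrt s$, we obtain
\begin{equation}\label{light}
\norm{\psi u(s)}_2^2\le\int_N\rho(s)\le Cs^{-1/2}.
\end{equation}

\emph{Step 3: the nonlinear term.} The function $v=\psi u$ solves
\[
i\partial_tv+\Delta v+g(|u|^2)v=2\nabla\psi\cdot\nabla u+u\Delta\psi ,
\]
and the right side is $O(s^{-1/2})$ in $L^2$. We have $|g(|u|^2)|\le C(1+|u|^{\alpha_2})$. Let $r=2+\alpha_2$ and $\frac2q+\frac dr=\frac d2$, so that $q>2$. On any interval $I'\subset I$,
\[
\big\lVert|u|^{\alpha_2}v\big\rVert_{L^{q'}L^{r'}}\le C|I'|^{1-2/q}\norm{v}_{L^qL^r}.
\]
We apply the Strichartz estimates \cite{Ca} on a bounded number of short intervals. By \eqref{light}, each Strichartz norm of $v$ on $I$ is $O(s^{-1/4})$. Since $\sigma_i<2/d$, the time exponent paired with the space exponent $2+2\sigma_i$ exceeds $2+2\sigma_i$. Therefore $\int_I\int|v|^{2+2\sigma_i}\le Cs^{-(1+\sigma_i)/2}$. By \eqref{Phi2}, with $\kappa=\frac12\min(\sigma_1,1)$,
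\begin{equation}\label{almostconvex}
\int_I\max(-\Phi_{\zeta(s)}''(t),0)\,dt\le Cs^{-1-\kappa}.
\end{equation}

\emph{Step 4: changing the maximizer.} Let $s<s'\le s+1$, $\zeta=\zeta(s)$ and $\zeta'=\zeta(s')$. By maximality, $\Phi_{\zeta'}(s')-\Phi_{\zeta'}(s)\ge\Phi_\zeta(s')-\Phi_\zeta(s)$. Using \eqref{almostconvex} on $[s,s']$ for both $\zeta'$ and $\zeta$, we get
\[
\Psi(s')+Cs^{-1-\kappa}\ge\frac{\Phi_{\zeta'}(s')-\Phi_{\zeta'}(s)}{s'-s}\ge\frac{\Phi_\zeta(s')-\Phi_\zeta(s)}{s'-s}\ge\Psi(s)-Cs^{-1-\kappa}.
\]
Summing over unit steps gives $\Psi(t_1)\ge\Psi(T)-CT^{-\kappa}$. With \eqref{PsiP}, this completes the proof.
\end{proof}

Let $\nu$ be a finite measure with finite second moment, and let $X\ge0$. We say that solutions $u_n$ and times $T_n\to\infty$ form an \emph{outgoing sequence with data $(\nu,X)$} if, for all bounded continuous $h$,
\begin{equation}\label{out}
\int h(y)\rho_n(T_n)\,dx\to\int h\,d\nu,\qquad \int h(y)p_n(T_n)\,dx\to\int h(y)\,y\,d\nu ,
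\end{equation}
and if $E(u_n)\to\int|y|^2d\nu-\cB(\nu)+X$. Such solutions are uniformly bounded in $H^1$. We denote their velocity distributions by $\nu^n_t$.

We shall use Strassen's theorem \cite[Theorems 8 and 9]{St}. Let $\nu,\mu$ have equal masses and finite first moments. If $\int\varphi\,d\nu\le\int\varphi\,d\mu$ for all convex $\varphi$, there is a coupling under which the conditional mean of $y'$ given $y$ equals $y$. If $d=1$ and the inequality holds for nondecreasing convex $\varphi$, there is a coupling under which this mean is at least $y$.

\begin{proposition}[Transport estimate]\label{prop:transport}
Let $(u_n,T_n)$ be outgoing with data $(\nu,X)$. For every $L>0$ and every admissible $\varphi$,
\begin{gather}
\limsup_n\sup_{t\ge T_n}\nu^n_t(|y|>L)\le CL^{-2},\label{tight}\\
\liminf_n\inf_{t\ge T_n}P_\varphi(t,u_n(t))\ge\int\varphi\,d\nu .\label{Pmono}
\end{gather}
Given $t_n\ge T_n$, let $\cL$ be the set of all subsequential limits of $\nu^n_{s_n}$ with $s_n\in[T_n,t_n]$. Then
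\begin{equation}\label{key}
\sup_{\mu\in\cL}\cC(\nu,\mu)\le X+\sup_{\mu\in\cL}\cB(\mu)-\cB(\nu)<\infty .
\end{equation}
\end{proposition}

\begin{proof}
Since $|p|^2/\rho=|\nabla u|^2-|\nabla|u||^2$, every bounded Lipschitz function $k(t,x)$ satisfies
\begin{equation}\label{HJ}
\frac d{dt}\int k\rho\le\int(\partial_tk+|\nabla k|^2)\rho+\int\frac{|p|^2}\rho,
\qquad\int\frac{|p|^2}\rho=E(u)-E(|u|).
\end{equation}
Take $k=\min(|x|^2/4t,L^2s)$, for which $\partial_tk+|\nabla k|^2=0$, and integrate from $T_n$ to $s$:
\begin{multline}\label{moment}
\int\min(|y|^2,L^2)\,d\nu^n_s\le\int\min\Big(\frac{T_n}s|y|^2,L^2\Big)d\nu^n_{T_n}\\
+\frac1s\int_{T_n}^s\big(E(u_n)-E(|u_n(t)|)\big)dt .
\end{multline}
This gives \eqref{tight}. By \eqref{out}, $P_\varphi(T_n,u_n(T_n))\to\int\varphi\,d\nu$, so Proposition \ref{prop:mono} gives \eqref{Pmono}.

By \eqref{tight}, every sequence $\nu^n_{s_n}$ has a convergent subsequence, and the limit has mass $|\nu|$. Let $Y$ be the middle expression in \eqref{key}. It is finite, and nonnegative since $\nu\in\cL$. Lemma \ref{lem:conc} applied to $|u_n|$ shows that
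\[
\limsup_n\sup_{[T_n,t_n]}\big(E(u_n)-E(|u_n(t)|)\big)\le\int|y|^2d\nu+Y .
\]
Let $\nu^n_{s_n}\to\mu\in\cL$. We may assume that $T_n/s_n\to\lambda\in[0,1]$. Letting $n\to\infty$ and then $L\to\infty$ in \eqref{moment}, we find
\begin{equation}\label{mom2}
\int|y|^2d\mu\le\lambda\int|y|^2d\nu+(1-\lambda)\Big(\int|y|^2d\nu+Y\Big)\le\int|y|^2d\nu+Y .
\end{equation}

Next let $\varphi$ be admissible and put $\tilde\varphi=\Theta(\cdot/L)\varphi$, where $L\ge1$ and $\Theta$ is the cut-off of Lemma \ref{lem:conc}. With $\tau=\nu^n_t(|y|>L)$,
\[
\frac d{dt}\Big(t\int\tilde\varphi\,d\nu^n_t\Big)=P_{\tilde\varphi}(t)=P_\varphi(t)+O(L\tau+\tau^{1/2})\ge\int\varphi\,d\nu-\frac CL-o(1),
\]
uniformly for $t\ge T_n$. Integrate over $[T_n,s_n]$, divide by $s_n$, and let $n\to\infty$ and then $L\to\infty$. This gives $\int\varphi\,d\mu\ge\int\varphi\,d\nu$.

A mollified maximum of finitely many affine functions is admissible, so this inequality extends to all convex $\varphi$. For the coupling $\pi$ given by Strassen's theorem,
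\begin{equation}\label{pyth}
\int|y-y'|^2d\pi=\int|y|^2d\mu-\int|y|^2d\nu-2\int y\cdot(y'-y)\,d\pi ,
\end{equation}
and the last integral vanishes. By \eqref{mom2}, $\cC(\nu,\mu)\le Y$.
\end{proof}

\section{Stability of infinite soliton trains}\label{sec4}

Let $\varphi_L(y)=|y|^2$ for $|y|\le L$, and $\varphi_L(y)=2L|y|-L^2$ otherwise. This function is admissible, and $\varphi_L-y\cdot\nabla\varphi_L=-\frac14|\nabla\varphi_L|^2$. Hence
\begin{equation}\label{gauge}
E\big(e^{-it\varphi_L(x/2t)}v\big)=E(v)-P_{\varphi_L}(t,v),\qquad v\in H^1 .
\end{equation}

\subsection{Proof of Theorem \ref{th1}}

Here $\nu$ is given by \eqref{nu}. We first recover the solitons from the velocity distribution.

\begin{lemma}\label{lem:dec}
Assume (T). Let $v_n$ be bounded in $H^1$, $t_n\to\infty$ and $\nu_{t_n}[v_n]\to\nu$. Suppose that
\[
\limsup E(v_n)\le E_\infty:=\int|y|^2d\nu-\cB(\nu),\qquad \liminf P_{\varphi_L}(t_n,v_n)\ge\int\varphi_Ld\nu
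\]
for all large $L$. Then $E(v_n)\to E_\infty$. Along a subsequence, $v_n=\sum_je^{i\xi_j\cdot x}\psi_{j,n}+\eta_n$ with $\psi_{j,n}\in\cS(m_j)$, $\norm{\eta_n}_{L^{2+\alpha_2}}\to0$ and $\norm{\eta_n}_{H^1}\to\norm{u_+}_{H^1}$.
\end{lemma}

\begin{proof}
Let $L_n\to\infty$ so slowly that $\liminf P_{\varphi_{L_n}}(t_n,v_n)\ge\int|y|^2d\nu$. Put $S_n=t_n\varphi_{L_n}(x/2t_n)$ and $w_n=e^{-iS_n}v_n$. By \eqref{gauge}, $\limsup E(w_n)\le-\cB(\nu)$. As $|w_n|=|v_n|$, the sequence $w_n$ is bounded in $H^1$. Lemma \ref{lem:conc} then gives $E(w_n)\to-\cB(\nu)$, and hence $E(v_n)\to E_\infty$.

The same lemma shows that each $w_{j,n}$ is a minimizing sequence at mass $m_j$. By Lemma \ref{lem:B} and a diagonal extraction, there are points $z_{j,n}$ such that $w_{j,n}(\cdot+z_{j,n})\to\psi_j\in\cS(m_j)$ in $H^1$. Necessarily $z_{j,n}/2t_n\to\xi_j$. Thus
\[
S_n(x+z_{j,n})-S_n(z_{j,n})\to\xi_j\cdot x
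\]
locally uniformly. For suitable phase rotations $\psi_{j,n}$ of $\psi_j(\cdot-z_{j,n})$, we therefore have
\[
\norm{e^{iS_n}w_{j,n}-e^{i\xi_j\cdot x}\psi_{j,n}}_2\to0 .
\]
Define $\eta_n$ with these $\psi_{j,n}$. By \eqref{sum} and Lemma \ref{lem:B}(ii), the tails of the series are small in $H^1$, uniformly in $n$. So \eqref{rest} gives $\nu_{t_n}[\eta_n]\to|\hat u_+|^2dy$. This measure has no atom, so the mass of $\eta_n$ in unit balls tends to $0$ uniformly. By the vanishing lemma, $\eta_n\to0$ in $L^{2+\alpha_1}\cap L^{2+\alpha_2}$. Also $M(\eta_n)\to M(u_+)$.

All sequences of translates of $\eta_n$ tend weakly to $0$ in $H^1$, and $|z_{j,n}-z_{k,n}|\to\infty$ for $j\ne k$. The energy therefore decouples:
\[
E(v_n)=\sum_j\big(m_j|\xi_j|^2-B(m_j)\big)+\norm{\nabla\eta_n}_2^2+o(1).
\]
Comparing with $E_\infty$, we get $\norm{\nabla\eta_n}_2\to\norm{\nabla u_+}_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
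Suppose that the theorem fails for some $\e$. Then there are solutions $u_n$ and times $t_n\ge T_n\to\infty$ such that $\norm{u_n(T_n)-W(T_n)}_{H^1}\to0$ and the conclusion fails at time $t_n$.

The sequence $(u_n,T_n)$ is outgoing with data $(\nu,0)$. Indeed, \eqref{out} holds for each soliton because ground states have zero momentum. For the free wave it follows from
\[
\big\lVert e^{it\Delta}w-(2it)^{-d/2}e^{i|x|^2/4t}\hat w(x/2t)\big\rVert_2\to0,\qquad w\in L^2,
\]
applied to $u_+$ and $\nabla u_+$. Cross terms in \eqref{out} and in the energy vanish in the limit, since the solitons separate and the free wave disperses. The tail of the series is controlled by \eqref{sum}.

We claim that
\begin{equation}\label{frozen}
\sup_{t\ge T_n}\dd(\nu^n_t,\nu)\to0 .
\end{equation}
If not, there is $\delta_1\in(0,\delta_0]$ such that, along a subsequence, $\dd(\nu^n_t,\nu)$ reaches $\delta_1$ at a first time $t_n'>T_n$. Let $\cL$ be the limit set for the intervals $[T_n,t_n']$. All its elements lie within $\delta_1$ of $\nu$, and one of them lies at distance exactly $\delta_1$. By \eqref{key} and Proposition \ref{prop:static}(ii),
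\[
\sup_{\cL}\cC(\nu,\cdot)\le\theta'\sup_{\cL}\cC(\nu,\cdot)<\infty .
\]
Hence $\cL=\{\nu\}$, a contradiction. This proves \eqref{frozen}.

By \eqref{frozen} and \eqref{Pmono}, Lemma \ref{lem:dec} applies to $v_n=u_n(t_n)$. So the conclusion of the theorem holds at time $t_n$ for some large $n$, contrary to our choice.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}

Take any $t_n\ge T_n\to\infty$, and let $u_n$ be the solution of the statement with $T=T_n$. Since the $U_j$ have zero momentum, this sequence is outgoing with data $(\nu,X)$. By \eqref{key} and Proposition \ref{prop:static}(i), the finite number $D=\sup_{\cL}\cC(\nu,\cdot)$ satisfies $D\le X+\theta D$. So every subsequence of $\nu^n_{t_n}$ has a limit point $\mu$ with $\cC(\nu,\mu)\le X/(1-\theta)$.

Next, $E(|v|)\le E(e^{-it\varphi_L}v)$. By \eqref{gauge} and \eqref{Pmono}, letting $L\to\infty$,
\[
\limsup E(|u_n(t_n)|)\le X-\cB(\nu)=\sum_jE(U_j).
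\]
Since $T_n$ and $t_n$ were arbitrary, the theorem follows. \qed

\section{Stability of infinite kink-soliton trains}\label{sec5}

In this section $d=1$ and $f$ is given by \eqref{double}. As in \cite{HKP}, we use the conserved quantity
\[
H(u)=\int|\partial_xu|^2+V(|u|).
\]
It is finite on $K(t)+H^1$ and equals $E+\om_0M$ on $H^1$. By \eqref{V} it controls $\norm u_\infty+\norm{\partial_xu}_2$, so the usual local solutions in $K+H^1$ are global. If $a=|w|$ tends to $b$ at $-\infty$ and to $0$ at $+\infty$, then
\begin{equation}\label{bogo}
H(w)=h_0+\int\big(a'+\sqrt{V(a)}\big)^2+\int\frac{(\im\bar ww')^2}{|w|^2},\qquad h_0:=2\int_0^b\sqrt V=H(\phi_K).
\end{equation}

We also have
\begin{equation}\label{om0}
\om^+\le\om_0 .
\end{equation}
Indeed, $\om_0m-B(m)$ is the infimum of $H$ over symmetric decreasing functions of mass $m$. Removing a central interval from such a function and gluing the two ends lowers $H$, and it yields any smaller mass. Hence $\om_0m-B(m)$ is nondecreasing.

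We treat the kink as a reservoir of mass, placed at a small velocity $c>0$, whose binding energy is linear. Put $\tilde\om=\om_0+c^2$. By \eqref{SK}, after increasing $\theta<1$, we can fix $c\in(0,y_*/4)$ so small that
\begin{equation}\label{SK2}
\tilde\om-\om^-(\nu\{y\})\le\theta(y-c)^2,\qquad y\in\supp\nu .
\end{equation}
For a measure $\tilde\mu$ on $[c,\infty)$ with restriction $\mu$ to $(c,\infty)$, set
\[
\tilde\cB(\tilde\mu)=\tilde\om\,\tilde\mu\{c\}+\cB(\mu).
\]

\begin{lemma}\label{lem:staticK}
Let $m_0>0$ and $\tilde\nu=\nu+m_0\delta_c$. Proposition \ref{prop:static}(ii) holds for $\tilde\cB$ and $\tilde\nu$, among measures on $[c,\infty)$.
\end{lemma}

\begin{proof}
We follow the proof of that proposition, with $r_0$ decreased so that $2r_0<y_*-c$, and with $\theta\ell^2\ge\tilde\om$. Short moves from $c$ and short moves from $\supp\nu$ then end in disjoint sets. The former cannot increase $\tilde\cB$, since $B(m)\le\tilde\om m$. The latter are covered by Step 1. So \eqref{short} holds.

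In Step 2, add $c$ to $Z$ and set $q(c)=q'(c)=\tilde\om$. By \eqref{om0}, $q'\le\tilde\om$ everywhere. Thus $q'(y')-q(y)\le0$ if $y=c$. If $y\ne c$ and $|y'-c|\le\varrho$, we use \eqref{SK2} in place of \eqref{S1}. The other pairs are treated as before.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}

Consider solutions $u_n$ and times $t_n\ge T_n\to\infty$ with $\norm{(u_n-K-W)(T_n)}_{H^1}\to0$. It is enough to prove the conclusion at time $t_n$, along a subsequence, with errors tending to $0$. As in Section \ref{sec4}, \eqref{out} holds for $h$ supported in $(0,\infty)$, and
\begin{equation}\label{Hlim}
H(u_n)\to h_0+\om_0|\nu|+\int y^2d\nu-\cB(\nu).
\end{equation}
Inequality \eqref{HJ} holds for weights vanishing on $x\le0$, now with $\int p^2/\rho=H(u)-H(|u|)$.

\emph{Step 1: the reservoir.} Use \eqref{HJ} on $[T_n,s]$ with $k=\min((cx-c^2t)_+,c^2s)$. This gives
\[
\nu^n_s((c,\infty))\le\nu^n_{T_n}((c/2,\infty))+c^{-2}H(u_n).
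\]
Hence there is $m_0>0$ such that $\nu^n_t((c,\infty))\le|\nu|+m_0$ for all $n$ and all $t\ge T_n$. In particular $u_n(t)$ is uniformly bounded in $H^1(x>2ct)$. Let $\tilde\nu^n_t$ be the restriction of $\nu^n_t$ to $(c,\infty)$, plus an atom at $c$ that brings the total mass to $|\nu|+m_0$. It depends continuously on $t$, and $\tilde\nu^n_{T_n}\to\tilde\nu=\nu+m_0\delta_c$.

\emph{Step 2: the second moment.} For $L>c$ take
\[
k=\min\big(\max(x_+^2/4t,\,c^2t),\,L^2s\big)-c^2t,\qquad T_n\le t\le s .
\]
This weight vanishes for $y\le c$, and $\partial_tk+(\partial_xk)^2=-c^2$ for $y>c$. Moreover
\[
\int k\rho_n+c^2t|\tilde\nu|=\int\min(ty^2,L^2s)\,d\tilde\nu^n_t .
\]
So \eqref{moment} holds for $\tilde\nu^n_t$, with the last integrand replaced by
\[
Q_n(t)=H(u_n)-H(|u_n(t)|)+c^2\tilde\nu^n_t\{c\}.
\]
In particular \eqref{tight} holds for $\tilde\nu^n_t$.

Suppose $\tilde\nu^n_{s_n}\to\tilde\mu$, and let $c'>c$ with $\tilde\mu\{c'\}=0$. Split $|u_n(s_n)|$ at $y=c'$ by a quadratic partition of unity, with a transition region that shrinks slowly in $y$. This changes $H$ by $o(1)$. We bound the left piece by \eqref{bogo} and the right piece by Lemma \ref{lem:conc}. Letting $c'\downarrow c$, we get
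\[
\liminf H(|u_n(s_n)|)\ge h_0+\om_0|\mu|-\cB(\mu).
\]
We have $\limsup\tilde\nu^n_{s_n}\{c\}\le\tilde\mu\{c\}$ and $|\nu|-|\mu|=\tilde\mu\{c\}-m_0$. With \eqref{Hlim}, this yields
\[
\limsup Q_n(s_n)\le\int y^2d\tilde\nu+\tilde\cB(\tilde\mu)-\tilde\cB(\tilde\nu).
\]
Let $\tilde\cL$ be the limit set of the measures $\tilde\nu^n_t$ over any intervals $[T_n,t_n']$. As in \eqref{mom2}, we conclude that
\begin{equation}\label{mom2K}
\int y^2d\tilde\mu-\int y^2d\tilde\nu\le\sup_{\tilde\cL}\tilde\cB-\tilde\cB(\tilde\nu),\qquad\tilde\mu\in\tilde\cL .
\end{equation}

\emph{Step 3: the distribution does not move.} Let $\varphi$ be admissible and vanish on $(-\infty,c']$ for some $c'>c$. In the proof of Proposition \ref{prop:mono}, include the zero function among the tangent planes. For large $\Lambda$ and $T$, the weights $a_{\zeta(s)}$ and the cut-offs $\psi$ are then supported in $x>2ct$, where $u_n$ is uniformly bounded in $H^1$.

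One change is needed, since a large shift $\zeta$ would bring the weight onto the kink. We maximize over $|\zeta|\le\zeta_0$, where $\zeta_0=\min(1,c'-c)$. All these weights are supported in $x>2ct$ for large $t$, so again $|\zeta(s)|=O(1/\Lambda)$. For large $\Lambda$ and $s$, the competitors $\zeta(s)-hz/s$ in \eqref{second} lie in this range. The rest of the proof is unchanged.

So \eqref{Pmono} holds for such $\varphi$. The truncation argument of Proposition \ref{prop:transport} then gives $\int\varphi\,d\tilde\mu\ge\int\varphi\,d\tilde\nu$ for $\tilde\mu\in\tilde\cL$. These $\varphi$ approximate the functions $(y-z)_+$ with $z\ge c$. Both measures live on $[c,\infty)$ and have the same mass, so the inequality holds for all nondecreasing convex functions. For the coupling given by the second form of Strassen's theorem, the last integral in \eqref{pyth} is nonnegative, because $y>0$. By \eqref{mom2K},
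\[
\sup_{\tilde\cL}\cC(\tilde\nu,\cdot)\le\sup_{\tilde\cL}\tilde\cB-\tilde\cB(\tilde\nu)<\infty .
\]
Using Lemma \ref{lem:staticK} as in the proof of \eqref{frozen}, we obtain
\[
\sup_{t\ge T_n}\dd(\tilde\nu^n_t,\tilde\nu)\to0 .
\]

\emph{Step 4: the solitons.} At time $t_n$, the mass of $u_n$ with $y$ in any compact subset of $(c,y_*)$ tends to $0$. Hence $\nu_{t_n}[u_n^+]\to\nu$ and
\begin{equation}\label{splitK}
H(u_n)=H(u_n^-)+\om_0|\nu|+E(u_n^+)+o(1).
\end{equation}
By \eqref{bogo} and \eqref{Hlim}, $\limsup E(u_n^+)\le\int y^2d\nu-\cB(\nu)$.

Let $L>y_*$. The tangent to $y^2$ at $y_*/2$ vanishes at $y_*/4>c$. So there is an admissible $\varphi$ that vanishes near $(-\infty,c]$ and equals $\varphi_L$ on $[y_*/2,\infty)$. For this function, Step 3 gives
\[
P_{\varphi_L}(t_n,u_n^+)=P_\varphi(t_n,u_n)+o(1)\ge\int\varphi_Ld\nu-o(1).
\]
Lemma \ref{lem:dec} now provides the decomposition of $u_n^+$. It also gives the limit of $E(u_n^+)$, so $H(u_n^-)\to h_0$ by \eqref{splitK}.

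\emph{Step 5: the kink.} Let $a_n=|u_n^-(t_n)|$. By \eqref{bogo}, the second term of \eqref{kinkclose} tends to $0$, and $a_n'+\sqrt{V(a_n)}\to0$ in $L^2$. Translate so that $a_n(0)=\phi_K(0)$. Since $\sqrt V$ is locally Lipschitz, Gronwall's lemma gives $a_n\to\phi_K$ in $H^1([-R,R])$ for every $R$.

As $H(a_n)\to H(\phi_K)$, the energy of $a_n$ outside $[-R,R]$ is small when $R$, and then $n$, are large. This energy bounds $2\int_{|x|>R}|a_n'|\sqrt{V(a_n)}$. So $a_n$ stays near $b$ for $x<-R$ and near $0$ for $x>R$. By \eqref{V}, the same energy then controls $\norm{a_n-b}^2_{H^1(x<-R)}+\norm{a_n}^2_{H^1(x>R)}$. Hence $\norm{a_n-\phi_K}_{H^1}\to0$, which proves \eqref{kinkclose} and the theorem. \qed

\end{document}
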